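\documentclass[11pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\X}{\mathcal{X}}

\begin{document}

\title{On the Effect of Viscosity in the De Gregorio Model}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the viscous De Gregorio equation on the real line develops singularities in finite time from smooth, compactly supported data. The result holds for the Laplacian and for every fractional dissipation $\Lambda^\sigma$, $0<\sigma\le2$. Every odd datum which is nonpositive on the positive half-line and has nonzero slope at the origin blows up once the viscosity is small enough, and the lifespan converges to the inviscid lifespan as the viscosity vanishes.

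We also show that viscosity can be the cause of the singularity: for every positive viscosity there are smooth data whose inviscid solution is global and whose viscous solution blows up. Thus Schochet's paradox for the Constantin--Lax--Majda equation survives the addition of transport, in a stronger form. The proofs use neither a self-similar profile nor a computer. They couple a Fisher information with a weighted integral of the reciprocal of the vorticity.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Synopsis}

The De Gregorio equation is a one-dimensional model of the three-dimensional vorticity equation in which transport and vortex stretching have their natural relative strength. Much is now known about the competition between these two effects. This paper concerns the third effect present in the Navier--Stokes equation, viscosity, and answers two questions on the real line.

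The first question is whether the viscous model is globally regular. We show that it is not, for any order of dissipation up to that of the Laplacian. The second goes back to the origin of the model. Schochet found that viscosity can bring forward the blow-up of the Constantin--Lax--Majda equation, and this unphysical feature was one of the reasons for restoring the transport term. We show that in the restored model viscosity can turn a global smooth solution into a singular one.

Both facts come from one mechanism. A bump of vorticity with a fixed slope at the origin is spread by its own velocity, and its height grows in proportion to its width. Viscosity has too little time to destroy this slope. On the other hand, it immediately creates a slope where there was none.

\subsection{A short history of the problem}

\subsubsection{The inviscid models}

Constantin, Lax, and Majda \cite{CLM} solved the equation $\partial_t\omega=\omega H\omega$ explicitly and found singularities. De Gregorio \cite{DG1,DG2} added transport, and Okamoto, Sakajo, and Wunsch \cite{OSW} gave the transport term a coefficient $a$, so that $a=1$ is De Gregorio's model. Elgindi and Jeong \cite{EJ} constructed smooth self-similar blow-up for small $|a|$, and H\"older continuous blow-up for every $a$.

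For $a=1$ on the line, Chen, Hou, and Huang \cite{CHH} proved blow-up from smooth data by a computer-assisted stability analysis of an expanding self-similar profile. Further profiles were found in \cite{HTW}, and Huang and Li \cite{HL} obtained asymptotically self-similar blow-up from $C_c^\infty$ data for all $a\le1$. In the other direction, Lei, Liu, and Ren \cite{LLR} proved global regularity for vorticity of one sign. Chen \cite{C2} proved it for a class of odd periodic data, and Hou, Qin, and Song \cite{HQS1} for a class of odd data on the line with zero slope at the origin.

\subsubsection{The viscous models}

Schochet \cite{Sch} gave explicit singular solutions for $a=0$ with Laplacian viscosity. Further explicit solutions for $a=0$ and $a=\frac12$ are in \cite{ALSS}, and \cite{LSSA} is a recent study of viscous collapse.

The closest earlier work is that of Chen \cite{C1}. He proved viscous blow-up for $a$ near $\frac12$ by perturbing an explicit profile. For $a>-1$ and dissipation slightly stronger than $\Lambda$, he proved global regularity for data of one sign and for odd data that are nonnegative on $(0,\infty)$. For the remaining class, odd data that are nonpositive on $(0,\infty)$, he showed that blow-up at time $T$ is equivalent to $\int_0^T\partial_xu(t,0)\,dt=\infty$. To our knowledge it was not known whether this can happen for De Gregorio's model with any positive viscosity.

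\subsection{The setting and the main results}

Let $\Lambda=(-\partial_x^2)^{1/2}$, $0<\sigma\le2$ and $\nu\ge0$. We study
\begin{equation}\label{eq:DG}
\partial_t\omega+u\,\partial_x\omega=\omega\,\partial_xu-\nu\Lambda^\sigma\omega,\qquad u=-\Lambda^{-1}\omega,\qquad x\in\R.
\end{equation}
Thus $\partial_xu=H\omega$, and $\sigma=2$ is the usual viscosity. Let
\[
\X=\{\omega_0\in C_c^\infty(\R):\ \omega_0\text{ is odd and }\omega_0\le0\text{ on }(0,\infty)\}.
\]
We write $T_\nu=T_\nu(\omega_0)\in(0,\infty]$ for the lifespan of the smooth solution.

\begin{theorem}\label{thm:1}
Let $0<\sigma\le2$, and let $\omega_0\in\X$ satisfy $\omega_0'(0)\neq0$. There is $\nu_0>0$ such that $T_\nu<\infty$ for every $0\le\nu\le\nu_0$. Moreover:
\begin{enumerate}
\item[(i)] $\displaystyle\int_0^{T_\nu}\|\omega(t)\|_{L^\infty}\,dt=\int_0^{T_\nu}\partial_xu(t,0)\,dt=\infty$.
\item[(ii)] With $C$ independent of $\nu$,
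\[
|\omega(t,x)|\le C|x|\,\min\Big\{(1+|x|)^{\sigma/2},\ \log^3\Big(e+\frac1{T_\nu-t}\Big)\Big\}.
\]
\item[(iii)] $T_\nu\to T_0$ as $\nu\to0$.
\end{enumerate}
\end{theorem}

\begin{remark}\label{rem:scaling}
If $\omega$ solves \eqref{eq:DG}, then $\alpha\,\omega(\alpha t,x/\lambda)$ solves it with viscosity $\alpha\lambda^\sigma\nu$. Hence, for any fixed $\nu>0$, all large multiples and all wide dilates of $\omega_0$ blow up. Taking $\alpha=\lambda^{-\sigma}$ and $\lambda\to\infty$ gives singular solutions whose data are arbitrarily small in any $C^k$ norm. The case $\nu=0$ is included in the theorem because it is needed for (iii).
\end{remark}

The second theorem says that the singularity may be absent without viscosity.

\begin{theorem}\label{thm:2}
Let $0<\sigma\le2$. For every $\nu>0$ there are data in $\X$ for which
\[
T_0=\infty\qquad\text{and}\qquad T_\nu<\infty.
\]
In fact, if $\omega_0$ is as in Theorem \ref{thm:1} and $\nu>0$ is small enough, then $\omega_0$ is a limit in $H^1(\R)$ of such data.
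\end{theorem}

\begin{remark}
Take $\sigma=2$ and use the ansatz $\theta=x_2\,\omega(t,x_1)$, $U=(u,-x_2\partial_xu)$ of Castro and C\'ordoba \cite{CaCo}. Then \eqref{eq:DG} becomes the viscous surface quasi-geostrophic equation $\partial_t\theta+U\cdot\nabla\theta=\nu\Delta\theta$. Both theorems therefore apply to smooth infinite-energy solutions of that equation.
\end{remark}

\begin{remark}
By (ii) the vorticity stays bounded on bounded sets. As in the inviscid solutions of \cite{CHH}, its maximum escapes to infinity, while the velocity gradient at the origin becomes unbounded. The proofs use the whole line, the odd symmetry and the sign condition. They do not settle the periodic viscous problem; see Section \ref{sec:open}.
\end{remark}

\subsection{A toy model}

Following \cite{EJ}, replace $u$ by its linear part $p(t)x$ at the origin. The resulting equation is solved by
\[
\omega(t,x)=U(t)\,\big(e^{-s(t)\Lambda^\sigma}\omega_0\big)\Big(\frac x{U(t)}\Big),\qquad U'=pU,\quad s'=\nu U^{-\sigma},
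\]
with $U(0)=1$ and $s(0)=0$. The slope at the origin is $(e^{-s(t)\Lambda^\sigma}\omega_0)'(0)$. We observe that:
\begin{itemize}
\item If $U$ grows quickly, then $s(t)$ stays small, and a nonzero slope is almost preserved.
\item If $\omega_0\in\X$ is nontrivial and has zero slope, then the slope remains zero when $\nu=0$, but is nonzero for all $t>0$ when $\nu>0$.
\end{itemize}
In the full equation, a bump of slope $b$ and width $L$ generates a strain of size $bL$. This suggests $L'\approx bL^2$, and hence blow-up. What the toy model hides is that the true velocity is far from linear across the bump. We must exclude the possibility that the fluid leaving the origin piles up in a region of small vorticity instead of widening the bump.

\subsection{The main steps in the proofs}

Put $g=-\omega/x\ge0$ and $p(t)=\partial_xu(t,0)$.
\begin{enumerate}
\item \emph{An upper bound.} The Fisher information $\F=\int_0^\infty xg_x^2/g\,dx$, plus a weighted integral of $g$, grows at most at the rate $Cp$ and dissipates a positive quantity $\D$. This estimate rests on the conservation of $\int\omega_x^2/\omega$, discovered by Lei, Liu, and Ren \cite{LLR} for vorticity of one sign. Weighted integrals of $\omega$ were used for the inviscid equation in \cite{C2,HQS1}.
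\item \emph{A lower bound.} The density $1/\omega$ is transported by the inviscid flow, as was observed in \cite[Section 5]{EJ} and used for $a<1$ in \cite{HQS2}. Its integral $N$ between scale $1$ and a moving scale $L(t)$ also grows at most at the rate $Cp$, and we can move $L$ so that $L'\gtrsim L^2/N$.
\item \emph{Viscosity.} Viewed as a radial function on $\R^3$, $g$ is dissipated by $(-\Delta)^{\sigma/2}$. Both $\F$ and $N$ are convex, so the dissipation does not increase $\F$ and increases $N$ at most at a bounded exponential rate. No derivative is lost.
\item \emph{Closing the estimates.} An interpolation inequality bounds $p$ by a small multiple of $\D$ plus $C(1+N)^{2/3}L'/L$. Since $\frac23<1$, this gives $N\lesssim\log^3L$, so that $L'\gtrsim L^2/\log^3L$.
\end{enumerate}

\subsection{Organization of the paper}

Section \ref{sec:prelim} contains the local theory and the estimates for the velocity. The two functionals are studied in Section \ref{sec:func}. Theorems \ref{thm:1} and \ref{thm:2} are proved in Sections \ref{sec:blowup} and \ref{sec:induced}, and Section \ref{sec:open} lists two open questions. The Appendix collects facts about the Hilbert transform and the fractional Laplacian.

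\subsubsection*{Notation}
Constants $c,C>0$ may depend on $\sigma$ and may change from line to line. Spatial integrals without limits are over $(0,\infty)$. Even functions on $\R$ are identified with radial functions on $\R^3$, and $A=(-\Delta_{\R^3})^{\sigma/2}$. We fix a smooth, positive, radially nonincreasing function $\psi$ on $\R^3$ with $\psi(x)=|x|^{-3/2}$ for $|x|\ge1$, and set
\[
\mu(x)=x^3\psi(x)^2\quad(x\ge0),\qquad \Phi_R(x)=\big(1-|x|^2/R^2\big)_+^3 .
\]
Note that $\mu(0)=0$ and $\mu=1$ on $[1,\infty)$.

\section{The equation for the slope}\label{sec:prelim}

From now on we work with $q=-\omega$, so that
\begin{equation}\label{eq:q}
q_t+uq_x=u_xq-\nu\Lambda^\sigma q,\qquad u=\Lambda^{-1}q,\qquad u_x=-Hq .
\end{equation}

\subsection{Local theory}

The following facts are standard (compare \cite{OSW,C1}); we indicate the estimates behind them. Note that $\Lambda^{-1}q_0\in H^k$ for all $k$ whenever $q_0\in C_c^\infty$ is odd.

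\begin{proposition}\label{prop:local}
Let $q_0$ be odd, with $u_0\in H^k$ for all $k$. Then \eqref{eq:q} has a unique maximal solution, which is odd and satisfies $u\in C^1([0,T_\nu);H^k)$ for all $k$. Moreover:
\begin{enumerate}
\item[(a)] If $T_\nu<\infty$, then $\int_0^{T_\nu}\|q\|_{L^\infty}dt=\infty$.
\item[(b)] $T_\nu>t_0:=c/\|q_0\|_{H^1}$, and $\|q\|_{H^1}\le2\|q_0\|_{H^1}$ on $[0,t_0]$.
\item[(c)] If $t<T_0$, then $T_\nu>t$ for small $\nu$, and the solutions converge to the inviscid one in $C([0,t];H^k)$ as $\nu\to0$.
\item[(d)] If $\nu>0$ is fixed and $u_0^n\to u_0$ in $H^2$, then $q^n(t)\to q(t)$ in every $H^k$ for $0<t\le t_0/2$.
\end{enumerate}
\end{proposition}

\begin{proof}
Integration by parts and the Gagliardo--Nirenberg inequality give, for integers $k\ge1$,
\begin{equation}\label{eq:energy}
\frac d{dt}\|q\|_{H^k}^2+2\nu\|\Lambda^{\sigma/2}q\|_{H^k}^2\le C_k\big(\|q\|_{L^\infty}+\|Hq\|_{L^\infty}\big)\|q\|_{H^k}^2 .
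\end{equation}
For the low frequencies, write the nonlinearity as $-2qHq-(uq)_x$. The symbol of $q_1Hq_2+q_2Hq_1$ vanishes unless the two frequencies have the same sign, so
\[
\|\Lambda^{-1}(q_1Hq_2+q_2Hq_1)\|_{L^2}\le C\|q_1\|_{H^1}\|\Lambda^{-1}q_2\|_{L^2}.
\]
Together with the $L^2$ estimate for $q_1-q_2$, this shows that two solutions with viscosities $\nu_1,\nu_2$ satisfy
\begin{equation}\label{eq:diff}
\frac d{dt}\|u_1-u_2\|_{H^1}\le C\big(\|q_1\|_{H^1}+\|q_2\|_{H^1}\big)\|u_1-u_2\|_{H^1}+|\nu_1-\nu_2|\,\|\Lambda^\sigma u_2\|_{H^1}.
\end{equation}
Existence, uniqueness and (b) follow by the usual approximation argument. Statement (a) follows from \eqref{eq:energy} and $\|Hq\|_{L^\infty}\le C(1+\|q\|_{L^\infty}\log(e+\|q\|_{H^1}))$.

As long as the $H^1$ norm is bounded, \eqref{eq:energy} bounds all $H^k$ norms. Interpolating with \eqref{eq:diff} and using a continuity argument gives (c). If $\nu>0$ and the $H^1$ norm is bounded, \eqref{eq:energy} and interpolation show that $y=\|q\|_{H^k}^2$ satisfies $y'+cy^{1+\gamma}\le Cy$ for some $\gamma>0$. This bounds $y(t)$ for $t>0$ independently of $y(0)$, and (d) follows from \eqref{eq:diff} by interpolation.
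\end{proof}

\subsection{Lifting to three dimensions}

Define the smooth even functions
\[
g=\frac qx,\qquad v=\frac ux,\qquad w=xv_x=u_x-v,\qquad\text{and let}\quad p(t)=v(t,0).
\]
The Fourier transform of the radial function $g$ on $\R^3$ is a constant multiple of $\hat q(|\xi|)/|\xi|$. Hence $g\in H^k(\R^3)$ for all $k$, and $\Lambda^\sigma q=xAg$. Equation \eqref{eq:q} becomes
\begin{equation}\label{eq:g}
g_t+ug_x=wg-\nu Ag .
\end{equation}
On compact time intervals $v$ and $w$ are bounded, and $Af\le0$ at a global minimum of $f$. So \eqref{eq:g} has a comparison principle for $C^2$ functions vanishing at infinity. In particular $g\ge0$ is preserved.

We set
\[
I=\int q\,dx,\qquad \F[g]=\int\frac{xg_x^2}{g}\,dx,\qquad \D=\iint\frac{q(x)q(y)}{(x+y)^3}\,dx\,dy .
\]
The integrand of $\F$ is defined to be $0$ where $g=0$; at such points $g_x=0$. We call $q_0$ \emph{admissible} if it is as in Proposition \ref{prop:local}, $g_0\ge0$, and $I$ and $\F$ are finite. A nonnegative function $f$ with bounded second derivative satisfies $f_x^2\le2\|f_{xx}\|_{L^\infty}f$, so $-\omega_0$ is admissible for every $\omega_0\in\X$. Lemmas \ref{lem:L1} and \ref{lem:fisher} show that admissibility is preserved. All solutions below have admissible data.

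\begin{lemma}\label{lem:L1}
We have $I(t)\le I(0)\exp\big(\frac12\int_0^tp\big)$ and
\begin{equation}\label{eq:sup}
\|q\|_{L^\infty}\le\frac\pi2\,p+\sqrt{\F I}.
\end{equation}
\end{lemma}

\begin{proof}
The nonlinearity $2u_xq-(uq)_x$ is continuous in time with values in $L^1$, so $q\in C_tL^1$ by Duhamel's formula. The semigroup $e^{-s\Lambda^\sigma}$ is an $L^1$ contraction, and $2I=\|q\|_{L^1(\R)}$. Thus the upper right derivative of $I$ is at most $2\int u_xq$. We have $p=\frac2\pi\int g$, and \eqref{eq:half} gives
\[
2\int u_xq=\frac2\pi\iint\frac{q(x)q(y)}{x+y}\le\frac1{2\pi}\iint q(x)q(y)\Big(\frac1x+\frac1y\Big)=\frac12pI .
\]
For \eqref{eq:sup}, integrate $|q_x|\le g+x|g_x|$ and apply the Cauchy--Schwarz inequality.
\end{proof}

\subsection{Estimates for the velocity}

Since $q$ is odd,
\begin{equation}\label{eq:BS}
v(x)=\frac1\pi\int g(y)\,k\Big(\frac yx\Big)dy,\qquad k(r)=r\log\Big|\frac{1+r}{1-r}\Big|\ge2\min(1,r^2).
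\end{equation}
In particular $u\ge0$ on $(0,\infty)$. For $L>0$ define
\[
V(t,L)=\frac2\pi\int g(t,y)\min\Big(1,\frac{y^2}{L^2}\Big)dy\le p(t).
\]

\begin{lemma}\label{lem:vel}
The following estimates hold.
\begin{enumerate}
\item[(a)] $v(x)\ge V(t,L)$ for $0\le x\le L$.
\item[(b)] $|v(x)-p|+|w(x)|\le Cx\,\big(\|g\|_{L^\infty}+\F\big)$ for $x\ge0$.
\item[(c)] $p\le C\sqrt{R\D}+(L/R)^2\,V(t,L)$ for $0<R\le L$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) is immediate from \eqref{eq:BS}.

For (b), let $\kappa=k-2$. This function has a logarithmic singularity at $r=1$ and is $O(r^{-2})$ at infinity, so $\int|\kappa|\,dr$ and $\int\kappa^2r\,dr$ are finite. We have
\[
v(x)-p=\frac x\pi\int g(xr)\kappa(r)\,dr,\qquad w(x)=v(x)-p+\frac x\pi\int xr\,g_x(xr)\,\kappa(r)\,dr .
\]
The first integral is at most $C\|g\|_{L^\infty}$ in absolute value. For the second, use the Cauchy--Schwarz inequality and
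\[
\int|xr\,g_x(xr)|^2\,\frac{dr}r=\int yg_x(y)^2\,dy\le\|g\|_{L^\infty}\F .
\]

For (c), restricting the integral that defines $\D$ to $[r,2r]^2$ gives $\D\ge cr^{-1}\big(\int_r^{2r}g\big)^2$. Summing over $r=2^{-j}R$, $j\ge1$, we get $\int_0^Rg\le C\sqrt{R\D}$. Finally, $\frac2\pi\int_R^\infty g\le(L/R)^2V$.
\end{proof}

\begin{lemma}[Lower barrier]\label{lem:barrier}
Let $\nu\le1$, and let $R(t)\ge1$ be a $C^1$ function with $R'/R\le\min_{[0,R]}v$. If $g_0\ge\Phi_{R(0)}$, then
\[
g(t,\cdot)\ge\exp\Big(-\int_0^t\big(C+\max_{[0,R(s)]}|w(s,\cdot)|\big)\,ds\Big)\,\Phi_{R(t)} .
\]
\end{lemma}

\begin{proof}
We have
\begin{equation}\label{eq:cut}
(\partial_t+u\partial_x)\Phi_{R}=\Big(v-\frac{R'}R\Big)\,x\partial_x\Phi_R\le0,
\end{equation}
and $A\Phi_R\le C\Phi_R$ by Lemma \ref{lem:weights}. So the claimed lower bound is a subsolution of \eqref{eq:g}.
\end{proof}

\section{Two convex functionals}\label{sec:func}

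\subsection{The Fisher information}

\begin{lemma}\label{lem:fisher}
For $\nu\ge0$ and $0\le s<t<T_\nu$,
\begin{equation}\label{eq:fisher}
\F(t)+\frac4\pi\int_s^t\D\,dt'\le\F(s)-2\int_s^t\!\int gv_x\,dx\,dt' .
\end{equation}
Moreover $\big|\int gv_x\big|\le C\|q\|_{H^1}^2$.
\end{lemma}

\begin{proof}
For $\varepsilon>0$ let $G=g+\varepsilon$ and
\[
\F_\varepsilon[g]=\int\frac{xg_x^2}{G}\,dx=\frac1{4\pi}\int_{\R^3}\frac{|\nabla G|^2}{G}\,\frac{dx}{|x|}.
\]
This functional is differentiable along $C^1$ curves of nonnegative functions in $H^2(\R^3)$. We compute the contributions of the viscous and inviscid terms of \eqref{eq:g} separately.

\medskip
\textbf{(i) The viscous term.} The operator $P=e^{-sA}$ is convolution with a radial probability density. The Cauchy--Schwarz inequality and Newton's theorem give, respectively,
\[
\frac{|\nabla PG|^2}{PG}\le P\Big(\frac{|\nabla G|^2}{G}\Big),\qquad P\Big(\frac1{|x|}\Big)\le\frac1{|x|}.
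\]
Hence $\F_\varepsilon[e^{-sA}g]\le\F_\varepsilon[g]$. Differentiating at $s=0$ shows that the term $-\nu Ag$ makes a nonpositive contribution to $\F_\varepsilon'$.

\medskip
\textbf{(ii) The inviscid terms.} If $g_t=-ug_x+wg$, a direct computation using $w=u_x-u/x$ gives
\[
\partial_t\Big(\frac{xg_x^2}G\Big)+\partial_x\Big(u\,\frac{xg_x^2}G\Big)=2xg_xw_x\,\frac gG+\frac{xg_x^2}{G}\,\frac{\varepsilon w}{G}.
\]
The flux vanishes at $0$ and at $\infty$. Therefore
\[
\F_\varepsilon'\le2\int xg_xw_x\,\frac gG\,dx+\int\frac{xg_x^2}G\,\frac{\varepsilon w}G\,dx .
\]
By Hardy's inequality, $g$ and $v_x$ have $L^2(0,\infty)$ norms at most $C\|q\|_{H^1}$. This proves the last assertion of the lemma, and shows that $xg_x=q_x-g$ and $w_x=u_{xx}-v_x$ belong to $L^2(0,\infty)$.

Gr\"onwall's inequality now bounds $\F_\varepsilon$ on compact time intervals, uniformly in $\varepsilon$. By monotone convergence $\F$ is bounded there too. Letting $\varepsilon\to0$, dominated convergence gives
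\[
\F(t)\le\F(s)+2\int_s^t\!\int xg_xw_x\,dx\,dt' .
\]

\medskip
\textbf{(iii) The quadratic form.} From $q_x=g+xg_x$ and $u_{xx}=2v_x+xv_{xx}$ we obtain
\[
xg_xw_x=(q_x-g)(u_{xx}-v_x)=q_xu_{xx}-gv_x-(xgv_x)_x ,
\]
and $xgv_x=gw$ vanishes at $0$ and $\infty$. Since $q_x$ is even and $u_{xx}=-Hq_x$, identity \eqref{eq:half} and two integrations by parts give
\[
\int q_xu_{xx}\,dx=-\frac1\pi\iint\frac{q_x(x)q_x(y)}{x+y}\,dx\,dy=-\frac2\pi\,\D .
\]
This proves \eqref{eq:fisher}.
\end{proof}

The last term of \eqref{eq:fisher} has no sign. Outside the unit interval it is cancelled by the derivative of
\[
J=\int\mu\,g\,\frac{dx}x=\frac1{4\pi}\int_{\R^3}\psi^2g\,dx .
\]

\begin{lemma}\label{lem:J}
If $\nu\le1$, then
\[
J'\le2\int gv_x\,dx+C\int_0^1g\,\big(v+|v_x|\big)\,dx+CJ .
\]
Moreover $g(x)\le\sqrt{\F J}$ for $x\ge1$.
\end{lemma}

\begin{proof}
By \eqref{eq:g} and an integration by parts,
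\[
J'=\int g\,(2\mu v_x+\mu'v)\,dx-\frac\nu{4\pi}\int_{\R^3}g\,A(\psi^2)\,dx .
\]
The functions $\mu-1$ and $\mu'$ are bounded and vanish on $[1,\infty)$, and $|A(\psi^2)|\le C\psi^2$ by Lemma \ref{lem:weights}. For $x\ge1$, the Cauchy--Schwarz inequality gives $g(x)\le\int_1^\infty|g_x|\le\sqrt{\F J}$.
\end{proof}

\subsection{The reciprocal of the vorticity}

Suppose that $\nu\le1$, $L_0\ge4$, and $g_0\ge1$ on $[0,L_0]$. Define the moving scale $L(t)$ by
\begin{equation}\label{eq:L}
L'=L\,V(t,L),\qquad L(0)=L_0 .
\end{equation}
Since $0\le V\le p$, this equation has a nondecreasing solution on $[0,T_\nu)$, and
\begin{equation}\label{eq:Lup}
\log L(t)\le\log L_0+\int_0^tp .
\end{equation}
We abbreviate $V=V(t,L(t))$ and set
\[
\varphi=\psi\,\Phi_{L(t)},\qquad N=\frac1{4\pi}\int_{\R^3}\frac{\varphi^2}{g}\,dx=\int\frac{\mu\,\Phi_{L}^2}{q}\,dx,
\]
where the integrals are over $\{\varphi>0\}$. By Lemma \ref{lem:vel}(a) we may apply Lemma \ref{lem:barrier} with $R=L$. It shows that $h=\varphi/g$ is bounded on compact time intervals. In particular $N$ is finite and locally Lipschitz in time.

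\begin{lemma}\label{lem:N}
We have
\[
N'\le C\int_0^1\frac vg\,dx+CN\qquad\text{and}\qquad V\ge\frac{cL}N .
\]
\end{lemma}

\begin{proof}
Where $q>0$, equation \eqref{eq:q} gives $\partial_t(1/q)+\partial_x(u/q)=\nu Ag/(xg^2)$. Let $\chi=\mu\Phi_L^2$. Since $h$ is bounded, we may differentiate under the integral sign, and $\chi u/q$ vanishes at $x=0$ and $x=L$. Thus
\[
N'=\int\frac{\chi_t+u\chi_x}{q}\,dx+\frac\nu{4\pi}\int_{\R^3}h^2Ag\,dx .
\]
By \eqref{eq:cut}, $\chi_t+u\chi_x\le u|\mu'|$. So the first integral is at most $C\int_0^1v/g$.

For the second, apply Lemma \ref{lem:picone} with $G=g+\varepsilon$, followed by Lemma \ref{lem:weights}:
\[
\int_{\R^3}\frac{\varphi^2}{G^2}\,Ag\le2\int_{\R^3}\frac\varphi G\,A\varphi\le C\int_{\R^3}\frac{\varphi^2}G\le CN .
\]
We let $\varepsilon\to0$ by dominated convergence.

Finally, $\chi\ge c$ on $[L/4,L/2]$. The Cauchy--Schwarz inequality gives
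\[
\frac{L^2}{16}\le\Big(\int_{L/4}^{L/2}g\,dx\Big)\Big(\int_{L/4}^{L/2}\frac{dx}g\Big)\le CV\cdot LN .\qedhere
\]
\end{proof}

\section{Blow-up in the presence of viscosity}\label{sec:blowup}

\subsection{A sufficient condition}

\begin{proposition}\label{prop:main}
For every $M\ge1$ there is $L_*=L_*(M,\sigma)\ge4$ with the following property. Let $0\le\nu\le1$ and $L_0\ge L_*$, and let $q_0$ be admissible with
\begin{equation}\label{eq:hyp}
g_0\ge1\ \text{ on }[0,L_0],\qquad\|g_0\|_{L^\infty}\le M,\qquad\F[g_0]\le M,\qquad\int_{L_0}^\infty g_0\,\frac{dx}x\le M .
\end{equation}
Then $T_\nu\le1$. Moreover, with $L$ given by \eqref{eq:L} and $C=C(M,\sigma)$, for all $t<T_\nu$,
\begin{gather}
\|g(t)\|_{L^\infty}+\F(t)+\int_0^tp\le C\log^3L(t),\label{eq:c1}\\
T_\nu-t\le CL(t)^{-1/2},\qquad g(t,x)\le C(1+|x|)^{\sigma/2}.\label{eq:c2}
\end{gather}
\end{proposition}

\begin{proof}
Set
\[
Y=\F+J+N+\max_{[0,1]}g,\qquad Z=K\log^3L ,
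\]
where $K\ge1$ will be chosen in terms of $M$ and $\sigma$. Until $K$ is chosen, constants may depend on $M$ and $\sigma$, but not on $K$, $L_0$ or $\nu$.

By \eqref{eq:hyp}, $Y(0)\le C\log L_0$, so $Y(0)\le Z(0)/2$ for large $K$. Let $t_*\le T_\nu$ be the supremum of the times $t$ such that $Y\le Z$ on $[0,t]$. The last three terms of $Y$ are continuous. By Lemma \ref{lem:fisher}, $\F(t)\le\F(s)+O(t-s)$ for $s<t$ in any compact subinterval of $[0,T_\nu)$. Hence $t_*>0$, and $t_*=T_\nu$ will follow once we prove that $Y\le Z/2$ on $[0,t_*)$.

On $[0,t_*)$, Lemmas \ref{lem:J} and \ref{lem:vel}(b) give
\begin{equation}\label{eq:boot}
\|g\|_{L^\infty}\le Z,\qquad|v(x)-p|+|w(x)|\le CZx,\qquad|v_x|\le CZ .
\end{equation}

\medskip
\textbf{(i) The time interval is short.} By Lemma \ref{lem:N}, $L'\ge cL^2/Z$. Hence, for $a\ge0$ and $t<t_*$,
\begin{equation}\label{eq:short}
\int_t^{t_*}Z^a\,dt'\le C\int_{L(t)}^\infty\frac{(K\log^3\lambda)^{a+1}}{\lambda^2}\,d\lambda .
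\end{equation}
Given $K$, we choose $L_*$ so large that this implies
\begin{equation}\label{eq:small}
\int_0^{t_*}Z^{1+2/\sigma}\,dt\le1 .
\end{equation}
Since $Z\ge1$, we also have $t_*\le1$ and $\int_0^{t_*}Z\le1$.

\medskip
\textbf{(ii) The slope near the origin is preserved.} Lemma \ref{lem:barrier} with $R\equiv2$, together with \eqref{eq:boot} and \eqref{eq:small}, gives $g\ge c$ on $[0,1]$.

For an upper bound, consider
\[
\bar g=\beta(t)\,\psi^{-\sigma/3},\qquad\beta'=C_0Z^{1+2/\sigma}\beta,\qquad\beta(0)=2M\psi(0)^{\sigma/3}.
\]
The function $\bar g$ is radially nondecreasing and equals $\beta|x|^{\sigma/2}$ for $|x|\ge1$. Initially $\bar g>g$. Suppose that $g$ touches $\bar g$ for the first time at $(t,x)$, with $t<t_*$ and $x\ge0$. Since $\beta\ge1$ and $g\le Z$, we have $x\le Z^{2/\sigma}$, so $|w(x)|\le CZ^{1+2/\sigma}$. At this point $ug_x=u\bar g_x\ge0$, and $Ag\ge A\bar g\ge-C\bar g$ by Lemma \ref{lem:weights}. Therefore \eqref{eq:g} gives
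\[
C_0Z^{1+2/\sigma}\bar g=\bar g_t\le g_t\le CZ^{1+2/\sigma}\bar g ,
\]
which is impossible if $C_0$ is a large enough constant. By \eqref{eq:small}, $\beta\le C$. We have shown that on $[0,t_*)$,
\begin{equation}\label{eq:slope}
g\ge c\ \text{ on }[0,1],\qquad g\le C(1+|x|)^{\sigma/2}\ \text{ on }\R .
\end{equation}

\medskip
\textbf{(iii) Growth of the functionals.} We add the inequalities of Lemmas \ref{lem:fisher}, \ref{lem:J} and \ref{lem:N}. The terms $\int gv_x$ cancel. By \eqref{eq:boot} and \eqref{eq:slope}, the remaining terms on the right are at most $C(p+Z)$. Since $\int_0^{t_*}Z\le1$, we obtain
\begin{equation}\label{eq:Y}
Y(t)+\frac4\pi\int_0^t\D\le C\log L_0+C_1\int_0^tp
\end{equation}
with a constant $C_1\ge1$.

\medskip
\textbf{(iv) Control of the strain.} Apply Lemma \ref{lem:vel}(c) with $R=LZ^{-1/3}$. By Lemma \ref{lem:N}, $L\le CZV$, so $R\le CZ^{2/3}V$. Young's inequality gives
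\[
p\le C\sqrt{R\D}+Z^{2/3}V\le\frac{\D}{C_1}+CZ^{2/3}V .
\]
Since $V=(\log L)'$,
\[
\int_0^tZ^{2/3}V\,dt'\le\frac13K^{2/3}\log^3L(t).
\]
We insert these bounds in \eqref{eq:Y} and use $\frac4\pi>1$ to absorb the dissipation. The result is
\[
Y(t)+\int_0^t\D+\int_0^tp\le C_2K^{2/3}\log^3L(t),
\]
with $C_2$ independent of $K$. Now fix $K\ge(2C_2)^3$, and then $L_*$ as in (i). We get $Y\le Z/2$ on $[0,t_*)$. Hence $T_\nu=t_*\le1$.

Estimate \eqref{eq:c1} follows from the last display and \eqref{eq:boot}. Estimate \eqref{eq:c2} follows from \eqref{eq:short} with $a=0$ and from \eqref{eq:slope}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:1}}

Let $b=-\omega_0'(0)>0$, and choose $r>0$ such that $g_0\ge b/2$ on $[0,r]$. Apply the scaling of Remark \ref{rem:scaling} with $\alpha=4\lambda/b$. The new datum is
\begin{equation}\label{eq:rescaled}
\tilde g_0(x)=\frac4b\,g_0\Big(\frac x\lambda\Big),\qquad\text{with}\quad\tilde g_0\ge2\ \text{ on }[0,L_0],\quad L_0=r\lambda .
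\end{equation}
The three quantities bounded by $M$ in \eqref{eq:hyp} do not depend on $\lambda$. So we can fix $M$, and then $\lambda$ with $L_0\ge L_*$. The new viscosity $\alpha\lambda^\sigma\nu$ is at most $1$ when $\nu\le\nu_0:=\alpha^{-1}\lambda^{-\sigma}$, and Proposition \ref{prop:main} gives $T_\nu<\infty$. Statements (i)--(iii) are unaffected by this fixed rescaling, so we prove them for the rescaled solutions.

(i) The first integral diverges by Proposition \ref{prop:local}(a). Suppose that $\int_0^{T_\nu}p<\infty$. Then $L$ is bounded by \eqref{eq:Lup}, $\F$ is bounded by \eqref{eq:c1}, and $I$ is bounded by Lemma \ref{lem:L1}. Now \eqref{eq:sup} gives $\int_0^{T_\nu}\|q\|_{L^\infty}<\infty$, a contradiction.

(ii) By \eqref{eq:c2}, $\log L\le C\log(e+(T_\nu-t)^{-1})$. The claim follows from the bounds for $g$ in \eqref{eq:c1} and \eqref{eq:c2}.

(iii) Proposition \ref{prop:local}(c) gives $\liminf_{\nu\to0}T_\nu\ge T_0$. Let $\tau_\nu(t)=\int_0^tp$ for the solution with viscosity $\nu$. By \eqref{eq:c1} and \eqref{eq:c2},
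\[
T_\nu\le t+C\exp\big(-c\,\tau_\nu(t)^{1/3}\big)\qquad\text{for }t<T_\nu,
\]
with constants independent of $\nu$. For fixed $t<T_0$ we have $\tau_\nu(t)\to\tau_0(t)$ as $\nu\to0$. By (i), $\tau_0(t)\to\infty$ as $t\to T_0$. Hence $\limsup_{\nu\to0}T_\nu\le T_0$. \qed

\section{Singularities created by viscosity}\label{sec:induced}

\subsection{Inviscid solutions with zero slope}

The next proposition was proved by Hou, Qin, and Song \cite{HQS1} under an additional condition at the interior zeros of $\omega_0$. We include a short proof, in which Lemma \ref{lem:fisher} makes that condition unnecessary.

\begin{proposition}\label{prop:global}
If $\omega_0\in\X$ and $\omega_0'(0)=0$, then $T_0=\infty$.
\end{proposition}

\begin{proof}
For $\nu=0$ the solution remains compactly supported. By \eqref{eq:g} we have $g(t,0)=0$, so $q=O(x^3)$ at the origin. Let $I_3=\int qx^{-3}dx$. We claim that
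\begin{equation}\label{eq:I3}
I_3'\le-pI_3 .
\end{equation}
Write $u=px+x^2f$, where $f$ is smooth and odd, with $f=O(|x|^{-1})$ and $f_x=O(|x|^{-2})$ at infinity. Since $(Hu)_x=q$, two applications of \eqref{eq:divide} give
\[
F:=Hf=\frac1{x^2}\int_0^xq\,dy .
\]
Thus $F(0)=0$ and $q=x^2F_x+2xF$. Using \eqref{eq:q}, we find
\begin{align*}
I_3'=\int q\Big(\frac{2u_x}{x^3}-\frac{3u}{x^4}\Big)dx
&=-pI_3+\int(xF_x+2F)\Big(2f_x+\frac fx\Big)dx\\
&=-pI_3+\frac12\int_\R\Big(2xf_xHf_x+\frac{2fHf}x-3f\Lambda f\Big)dx .
\end{align*}
The first two terms in the last integral integrate to zero by \eqref{eq:moments}, since $\int_\R f_x=0$ and $f(0)=F(0)=0$. The third has a nonpositive integral. This proves \eqref{eq:I3}.

By \eqref{eq:I3}, Lemma \ref{lem:L1} and H\"older's inequality,
\[
p(t)\le\frac2\pi\big(I(t)^2I_3(t)\big)^{1/3}\le\frac2\pi\big(I(0)^2I_3(0)\big)^{1/3}.
\]
Hence $I$ grows at most exponentially. Since $g(t,0)=0$, the integral $\int g\,dx/x$ is finite, and by \eqref{eq:g} its time derivative is $2\int gv_x$. Lemma \ref{lem:fisher} then shows that $\F+\int g\,dx/x$ is nonincreasing. So $\|q\|_{L^\infty}$ grows at most exponentially by \eqref{eq:sup}, and Proposition \ref{prop:local}(a) applies.
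\end{proof}

\subsection{Proof of Theorem \ref{thm:2}}

By Remark \ref{rem:scaling} it suffices to prove the second assertion. Fix an even function $\zeta\in C_c^\infty((-2,2))$ with $0\le\zeta\le1$ and $\zeta=1$ on $[-1,1]$. Rescale $\omega_0$ as in \eqref{eq:rescaled}, drop the tildes, and set
\[
g_0^\delta(x)=g_0(x)\big(1-\zeta(x/\delta)\big),\qquad q_0^\delta=xg_0^\delta,\qquad0<\delta<1 .
\]
Then $-q_0^\delta\in\X$ vanishes near the origin, so its inviscid solution is global by Proposition \ref{prop:global}. The difference $q_0-q_0^\delta$ is odd and supported in $[-2\delta,2\delta]$, and its derivative is bounded uniformly in $\delta$. Hence $q_0^\delta\to q_0$ in $H^1$ and $u_0^\delta\to u_0$ in $H^2$ as $\delta\to0$.

Because $\F$ is invariant under dilations,
\[
\F[g_0^\delta]\le M_1:=2\F[g_0]+2\|g_0\|_{L^\infty}\F[1-\zeta].
\]
The number
\[
M=1+M_1+\|g_0\|_{L^\infty}+\int_{L_0}^\infty g_0\,\frac{dx}x
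\]
depends on neither $\delta$ nor $\lambda$. Choose $\lambda$ so that $L_0\ge L_*(M,\sigma)$. We then consider any $\nu>0$ small enough that the rescaled viscosity is at most $1$. Let $g$ and $g^\delta$ be the viscous solutions with data $g_0$ and $g_0^\delta$.

By Proposition \ref{prop:local}(b) and Lemma \ref{lem:fisher}, there is a time interval independent of $\delta$ on which all these solutions exist and satisfy $\F[g^\delta(t)]\le M_1+Ct$, with $C$ independent of $\delta$. Recall that $g_0\ge2$ on $[0,L_0]$, and that $g$ is continuous in time with values in $H^2(\R^3)$. We can therefore fix a small $t_1>0$ such that:
\begin{itemize}
\item $\F[g^\delta(t_1)]\le M$ for all $\delta$;
\item $g(t_1)$ satisfies the other three conditions in \eqref{eq:hyp} with strict inequalities.
\end{itemize}
Those three strict inequalities define an open subset of the radial functions in $H^2(\R^3)$. Since $\nu>0$, Proposition \ref{prop:local}(d) gives $g^\delta(t_1)\to g(t_1)$ in this space. Hence, for all small $\delta$, the admissible function $q^\delta(t_1)$ satisfies \eqref{eq:hyp}. By Proposition \ref{prop:main}, the rescaled viscous solution with datum $q_0^\delta$ blows up by time $t_1+1$. \qed

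\section{Two remaining questions}\label{sec:open}

The blow-up above needs unbounded room, so our argument says nothing about global regularity of the viscous equation on the circle. That question is not settled here.

On the line we have treated large Reynolds numbers. For $\sigma=2$ it seems possible that no largeness is needed. For odd decaying solutions, the impulse $\int_\R xq\,dx$ is invariant under the parabolic scaling, and it satisfies
\[
\frac d{dt}\int_\R xq\,dx=\|\Lambda^{1/2}u\|_{L^2}^2 .
\]
A solution that spread like a solution of the heat equation would make the right side of order $1/t$, which is not integrable. This heuristic suggests a Fujita phenomenon: \emph{every} nonzero datum in $\X$ may blow up for \emph{every} $\nu>0$. We have not proved this.

\appendix
\section{Appendix}

\subsection{Identities for the Hilbert transform}

We use $Hf(x)=\frac1\pi\,\mathrm{p.v.}\int_\R\frac{f(y)}{x-y}\,dy$, so that $\Lambda=H\partial_x$. If $f\in L^2(\R)$ is even (upper sign) or odd (lower sign), then
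\begin{equation}\label{eq:half}
\int_0^\infty fHf\,dx=\pm\frac1\pi\int_0^\infty\!\!\int_0^\infty\frac{f(x)f(y)}{x+y}\,dx\,dy .
\end{equation}
Indeed, the part of the kernel coming from $y>0$ is antisymmetric and contributes nothing. For smooth functions with the decay that occurs in Section \ref{sec:induced}, we also have the classical identities
\begin{equation}\label{eq:divide}
H\Big(\frac{f-f(0)}x\Big)=\frac{Hf-Hf(0)}x,
\end{equation}
\begin{equation}\label{eq:moments}
\int_\R xfHf\,dx=\frac1{2\pi}\Big(\int_\R f\,dx\Big)^2,\qquad\mathrm{p.v.}\!\int_\R\frac{fHf}x\,dx=\frac\pi2\big(f(0)^2-Hf(0)^2\big).
\end{equation}
The first follows from partial fractions and the second from symmetrization. The third is the identity $2H(fHf)=(Hf)^2-f^2$ evaluated at the origin.

\subsection{Inequalities for the dissipation}

For $\sigma<2$ we use the representation
\[
Af(x)=c_\sigma\,\mathrm{p.v.}\int_{\R^3}\frac{f(x)-f(y)}{|x-y|^{3+\sigma}}\,dy .
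\]

\begin{lemma}\label{lem:weights}
For $\theta\in\{-\sigma/3,\,1,\,2\}$ and $R\ge1$,
\[
|A(\psi^\theta)|\le C\psi^\theta,\qquad A\Phi_R\le C\Phi_R,\qquad A(\psi\Phi_R)\le C\psi\Phi_R .
\]
\end{lemma}

\begin{proof}
Let $f=\psi^\theta$. Then $f$ is comparable to $(1+|x|)^m$ with $m\in\{\sigma/2,-3/2,-3\}$, and $|\nabla^2f|\le Cf$. This proves the first bound for $\sigma=2$. For $\sigma<2$ it controls the region $|x-y|\le1$, and it remains to bound $\int_{|x-y|\ge1}f(y)|x-y|^{-3-\sigma}dy$.

If $m=\sigma/2$, use $f(y)\le Cf(x)|x-y|^{\sigma/2}$. If $m<0$, then $f(y)\le Cf(x)$ for $|y|\ge|x|/2$, and the region $|y|\le|x|/2$ contributes at most
\[
C(1+|x|)^{-3-\sigma}(1+|x|)^{3+m}\log(2+|x|)\le Cf(x).
\]

By scaling it suffices to prove the second bound for $R=1$. The function $A\Phi_1$ is continuous and bounded, so it is enough to show that it is nonpositive for $|x|\ge1-\eta$, for some $\eta>0$. If $\sigma<2$, this holds because $A\Phi_1<0$ on $\{|x|\ge1\}$. If $\sigma=2$, it follows from
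\[
\Delta\Phi_1=24|x|^2(1-|x|^2)_+-18(1-|x|^2)_+^2 .
\]

For the third bound, both $\psi$ and $\Phi_R$ are radially nonincreasing. Hence $\nabla\psi\cdot\nabla\Phi_R\ge0$ and $(\psi(x)-\psi(y))(\Phi_R(x)-\Phi_R(y))\ge0$. The product rule for $A$ then gives $A(\psi\Phi_R)\le\psi A\Phi_R+\Phi_RA\psi$, and we apply the first two bounds.
\end{proof}

The last lemma is a form of the convexity inequality of C\'ordoba and C\'ordoba \cite{CC}.

\begin{lemma}\label{lem:picone}
Let $\varphi\in C^2_c(\R^3)$, and let $G\ge\varepsilon>0$ be bounded together with its first two derivatives. Then
\[
\int_{\R^3}\frac{\varphi^2}{G^2}\,AG\,dx\le2\int_{\R^3}\frac\varphi G\,A\varphi\,dx .
\]
\end{lemma}

\begin{proof}
Put $h=\varphi/G$ and fix $x$. The function
\[
y\mapsto\frac{\varphi(y)^2}{G(y)}-2h(x)\varphi(y)+h(x)^2G(y)=G(y)\big(h(y)-h(x)\big)^2
\]
is nonnegative and vanishes at $y=x$. Applying $A$ at this minimum gives
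\[
A(\varphi^2/G)\le2hA\varphi-h^2AG .
\]
The left side has integral zero over $\R^3$.
\end{proof}

\end{document}
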